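\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Co}{Corollary}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\K}{\mathcal K}
\newcommand{\EE}{\mathbb E}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}
\title{On representations and property (T) of unitary groups of von Neumann algebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
Unitary groups of von Neumann algebras are among the basic examples of infinite-dimensional topological groups. In this paper we classify their representations and determine which factors have a unitary group with Kazhdan's property (T). The unitary group $U(M)$ always carries the strong operator topology, and a representation of a group is always unitary and strongly continuous.

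For the algebra of all bounded operators on $\ell^2$ the classification is a theorem of Kirillov \cite{Ki} and Olshanski \cite{Ol} (see also \cite{Pi} and \cite{Ne}): every representation is a direct sum of irreducible components of the tensor powers $(\ell^2)^{\otimes k}\otimes(\overline{\ell^2})^{\otimes l}$. Solecki \cite{So} treated the commutative algebra $L^\infty[0,1]$. For other algebras special classes of representations have been studied. Belti\c{t}\u{a} and Neeb \cite{BN} decomposed tensor powers of irreducible representations of $C^*$-algebras. Enomoto and Izumi \cite{EI} showed that the indecomposable characters of the unitary group of a II$_1$ factor with trace $\tau$ are the functions $\tau^k\overline{\tau}^{\,l}$, which describes the finite factor representations (see also \cite{Nes}). To the best of our knowledge, the problem of describing all representations has remained open for factors of types II and III.

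A \emph{multimodule of type $(k,l)$} over $M$ is a Hilbert space $\K$ with unital normal $*$-homomorphisms $\lambda_1,\ldots,\lambda_k$ and unital normal $*$-antihomomorphisms $\rho_1,\ldots,\rho_l$ from $M$ to $\mathcal B(\K)$ whose ranges commute pairwise. It carries the \emph{tensor representation}
$$T(u)=\lambda_1(u)\cdots\lambda_k(u)\rho_1(u^*)\cdots\rho_l(u^*).$$
We call $\K$ \emph{symmetric} if it is equipped with a representation of $S=S_k\times S_l$ which permutes the maps $\lambda_i$ and the maps $\rho_j$ by conjugation in the natural way. Morphisms of symmetric multimodules are bounded operators intertwining all $\lambda_i$, all $\rho_j$ and $S$. Let $\K^S$ be the space of $S$-fixed vectors, and let $\K^\circ$ be the closed linear span of the subspaces
\begin{equation}\label{EqTop}
\lambda_1(e)\cdots\lambda_k(e)\rho_1(1-e)\cdots\rho_l(1-e)\K^S,
\end{equation}
where $e$ runs over the projections of $M$. The space $\K^\circ$ is $T$-invariant. Denote the restriction of $T$ to it by $\pi_\K$. Our first result is the following:

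\begin{Th}\label{ThClass} Let $M$ be a von Neumann algebra without nonzero finite type I direct summands. Then:
\begin{itemize}
\item[$1)$] every representation of $U(M)$ is equivalent to $\bigoplus_{k,l\geqslant0}\pi_{\K_{k,l}}$, where $\K_{k,l}$ is a symmetric multimodule of type $(k,l)$, possibly zero;
\item[$2)$] if $\K$ and $\K'$ have different types, then $\Hom(\pi_\K,\pi_{\K'})=0$;
\item[$3)$] if they have the same type, then restriction is a bijection from $\Hom(\K,\K')$ onto $\Hom(\pi_\K,\pi_{\K'})$.
\end{itemize}
\end{Th}
\noindent In particular, irreducible representations of $U(M)$ correspond bijectively to irreducible symmetric multimodules, and all of them are norm continuous. Type $(0,0)$ gives the trivial representations, and multimodules of type $(1,1)$ are the usual Hilbert bimodules. For $M=\mathcal B(\ell^2)$ one recovers the theorem of Kirillov and Olshanski.

Bekka \cite{Be} deduced from that theorem that $U(\ell^2)$ has property (T). Ibarluc\'{\i}a \cite{Ib} later proved property (T) for all Roelcke precompact Polish groups. This class does not contain unitary groups of II$_1$ factors, since these are noncompact and have a complete bi-invariant metric. For groups with such metrics Pestov \cite{Pe} found obstructions to the existence of finite Kazhdan sets. On the other hand, Connes and Jones \cite{CJ} defined property (T) for the factor itself, by means of bimodules. It is natural to ask whether the two notions agree. Using Theorem \ref{ThClass} we show that they do:

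\begin{Th}\label{ThT} Let $M$ be a II$_1$ factor. The group $U(M)$ has Kazhdan's property (T) if and only if $M$ has property (T) of Connes and Jones.
\end{Th}
\noindent The substantial part is the implication from $M$ to $U(M)$. We know of no earlier example of a II$_1$ factor with a Kazhdan unitary group. For factors of all other types $U(M)$ has property (T) (see Corollary \ref{CoInf}). The Kazhdan set constructed for Theorem \ref{ThT} is compact, and we do not decide whether a finite one exists.

Both proofs start from an idea which Dudko and Grigorchuk \cite{DG} used for Koopman representations of weakly branch groups. They consider the projection onto the vectors fixed by all group elements supported in a given set. An exponential estimate identifies it with multiplication by the indicator of the complement, and so the underlying space is recovered from the representation. We replace sets by projections $p\in M$, and the elements supported in a set by $U(pMp)$. The corresponding projections $P_p$ allow us to recover the tensor degree from an arbitrary representation (Section \ref{SecBound}). An exponential estimate for their averages then gives a spectral gap which is uniform in the degree (Section \ref{SecT}).

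Subspaces of fixed vectors are also the basis of Olshanski's method \cite{Ol} for $U(\ell^2)$. Lemma \ref{LmDense} is a variant of the classical smoothing of vectors due to G{\aa}rding and Nelson. The weight arguments of Section \ref{SecClass} are in the spirit of the algebraic theory of $\mathfrak{sl}_n(B)$-modules (see \cite{MNS}).

\section{Preliminaries.}
We use standard facts on von Neumann algebras from \cite{Ta} and on representations of $U(n)$ from \cite{GW}. Scalar products are linear in the first argument. From now on $M$ satisfies the hypothesis of Theorem \ref{ThClass}, $G=U(M)$, and $\pi$ is a representation of $G$ in a Hilbert space $H$.

\subsection{Subgroups supported on projections.}
The algebra $M$ is the direct sum of an algebra of type II$_1$ and a properly infinite algebra. Hence for every $n$ it contains matrix units $e_{ij}$, $1\leqslant i,j\leqslant n$, with $\sum e_{ii}=1$. They give a decomposition $M=M_n\otimes B$, where $M_n=M_n(\mathbb C)$ and $B\cong e_{11}Me_{11}$, and an inclusion $U(n)\subset G$. We call a projection \emph{basic} if it equals $e_{11}$ for such a system with $n\geqslant2$.

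Fix a decreasing sequence of basic projections $p_r$ tending strongly to $0$. In type II$_1$ it is obtained by repeated halving. A properly infinite algebra is isomorphic to its tensor product with $\mathcal B(\ell^2(\{1,2,\ldots\}))$, and there we take the coordinate projections onto the multiples of $2^r$.

For a projection $p\in M$ set
$$G_p=\{v+1-p:v\in U(pMp)\}.$$
Let $H^p$ be the space of $G_p$-fixed vectors and $P_p$ the orthogonal projection onto it. Since $G_{1-p}$ commutes with $G_p$, the operators $\pi(G_{1-p})$ commute with $P_p$.

\begin{Lm}\label{LmP} The projection $P_p$ belongs to the strongly closed convex hull of $\pi(G_p)$. The projections $P_{p_r}$ increase to the identity.
\end{Lm}
\begin{proof} The vector $P_p\xi$ is the element of least norm in the closed convex hull of $\pi(G_p)\xi$. Applying this to finite multiples of $\pi$ gives the first statement (the Alaoglu--Birkhoff theorem). For $u\in G_{p_r}$ we have $u-1=(u-1)p_r$. So every neighborhood of $1$ in $G$ contains $G_{p_r}$ for large $r$, and
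$$\|P_{p_r}\xi-\xi\|\leqslant\sup_{u\in G_{p_r}}\|\pi(u)\xi-\xi\|\to0.\qedhere$$
\end{proof}

\subsection{Generators.}
For self-adjoint $a\in M$ define the self-adjoint, possibly unbounded, operator $L(a)$ by $\pi(e^{\ii ta})=e^{\ii tL(a)}$. If $a$ is a projection, then by periodicity $L(a)$ has integer spectrum. One has
\begin{equation}\label{EqCov}L(uau^*)=\pi(u)L(a)\pi(u)^*,\quad u\in G.\end{equation}
The next fact is well known.

\begin{Lm}\label{LmAdd} If $\eta\in\dom L(a)\cap\dom L(b)$, then $\eta\in\dom L(a+b)$ and $L(a+b)\eta=L(a)\eta+L(b)\eta$.
\end{Lm}
\begin{proof} Put $\zeta=L(a)\eta+L(b)\eta$ and $g_m=e^{\ii ta/m}e^{\ii tb/m}$. Then $m(\pi(g_m)\eta-\eta)\to\ii t\zeta$ and $\max_{j\leqslant m}\|g_m^j-e^{\ii jt(a+b)/m}\|\to0$. Passing to the limit in the identity $\pi(g_m^m)\eta-\eta=\sum_{j=0}^{m-1}\pi(g_m^j)(\pi(g_m)\eta-\eta)$ we get
$$\pi(e^{\ii t(a+b)})\eta-\eta=\ii\int_0^t\pi(e^{\ii s(a+b)})\zeta\,ds.\qedhere$$
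\end{proof}
\noindent Thus for fixed $\eta$ the map $a\mapsto L(a)\eta$ is real linear on a real subspace of $M$. We extend it by complex linearity and keep the notation $L(x)\eta$.

We say that $\pi$ is \emph{bounded by} an integer $c\geqslant1$ if $\|L(a)\|\leqslant c\|a\|$ for all self-adjoint $a$. In this case $L:M\to\mathcal B(H)$ is a bounded linear map preserving adjoints. Differentiating \eqref{EqCov} shows that $L([x,y])=[L(x),L(y)]$. Every element of $G$ has the form $e^{\ii a}$, so $L(M)$ and $\pi(G)$ have the same commutant.

\subsection{Multimodules.}\label{SubsecMod}
For a tensor representation one has $L(x)=\sum_i\lambda_i(x)-\sum_j\rho_j(x)$. Therefore $\|L(a)\|\leqslant(k+l)\|a\|$ and $L(1)=k-l$. For a projection $e$ we have $L(e)\leqslant k$, and \eqref{EqTop} is the eigenspace of $L(e)$ in $\K^S$ for the eigenvalue $k$.

Let $M=M_n\otimes B$ and $V=(\mathbb C^n)^{\otimes(k+l)}$. A multimodule $E$ of type $(k,l)$ over $B$ defines a multimodule $\K=V\otimes E$ over $M$ by
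$$\lambda_i(x\otimes b)=x_{(i)}\otimes\lambda_i(b),\qquad\rho_j(x\otimes b)=x^{\mathrm t}_{(k+j)}\otimes\rho_j(b).$$
Here the subscript indicates the tensor factor of $V$ on which the matrix acts, and $x^{\mathrm t}$ is the transpose. In the symmetric case $S$ acts diagonally, permuting the factors of $V$. In any multimodule over $M$ the $k+l$ copies of $M_n$ generate a unital representation of $\mathcal B(V)$. Hence every multimodule over $M$, symmetric or not, has the above form, and morphisms $V\otimes E\to V\otimes E'$ are exactly the operators $1\otimes A$ with $A\in\Hom(E,E')$.

\subsection{Property (T).}\label{SubsecT}
A topological group has \emph{property (T)} if there exist a compact subset $Q$, called a Kazhdan set, and $\epsilon>0$ such that $\sup_{g\in Q}\|\pi(g)\xi-\xi\|\geqslant\epsilon\|\xi\|$ for all vectors $\xi$ of all representations $\pi$ without nonzero fixed vectors.

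A vector $\eta$ of a bimodule over $M$ is \emph{central} if $x\eta=\eta x$ for all $x\in M$. A II$_1$ factor $M$ has \emph{property (T)} if there exist a finite set $F\subset M$ and $\delta>0$ such that every bimodule with a unit vector $\eta$ satisfying $\max_{x\in F}\|x\eta-\eta x\|\leqslant\delta$ has a nonzero central vector. By \cite{CJ}, Proposition 1, this is equivalent to the existence of a finite set $F\subset M$ and a constant $C$ such that for every vector $\eta$ of every bimodule
\begin{equation}\label{EqCJ}\mathrm{dist}(\eta,\{\text{central vectors}\})\leqslant C\max_{x\in F}\|x\eta-\eta x\|.\end{equation}
Since unitaries span $M$, we may take $F\subset U(M)$. If $M=M_n\otimes B$ has property (T), then so does $B$. Indeed, for a $B$-bimodule $E$ apply \eqref{EqCJ} to the vector $1\otimes\eta\in M_n\otimes E$, and use the matrix entries of the elements of $F$.

We denote the trace of a II$_1$ factor by $\tau$ and set $\|x\|_2=\tau(x^*x)^{1/2}$. This norm gives a complete bi-invariant metric defining the topology of $U(M)$.

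\section{Fixed vectors and boundedness of representations.}\label{SecBound}
The aim of this section is the following:
\begin{Prop}\label{PropBound} Every representation of $G$ is a direct sum of bounded representations.
\end{Prop}
The proof rests on three lemmas. Fix a basic projection $p=e_{11}$ and put $X_j=e_{1j}+e_{j1}$ for $2\leqslant j\leqslant n$. Consider the closed quadratic form
$$q_p(\eta)=\sum_{j=2}^n\|L(X_j)\eta\|^2\quad\text{with domain}\quad D_p=H^p\cap\bigcap_{j=2}^n\dom L(X_j).$$

\begin{Lm}\label{LmDense} The space $D_p$ is dense in $H^p$.
\end{Lm}
\begin{proof} Let $\xi\in H^p$ be a unit vector and $\epsilon>0$. The sets $\{u:\operatorname{Re}\varphi(1-u)<\delta\}$, where $\varphi$ is a normal state and $\delta>0$, form a base of neighborhoods of $1$ in $G$. So we can choose $\varphi$ and $\delta$ such that
\begin{equation}\label{EqCont}\operatorname{Re}(\pi(u)\xi,\xi)\geqslant1-\epsilon-\tfrac2\delta\operatorname{Re}\varphi(1-u)\quad\text{for all }u\in G.\end{equation}
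For $m\in\mathbb N$ put $s=s_m=(\epsilon\delta/2m)^{1/2}$. Let $g$ be the random unitary equal to $1$ with probability $\frac12$ and to each of $e^{\pm\ii sX_j}$ with probability $\frac1{4(n-1)}$. Then $\|1-\EE g\|\leqslant s^2$. The operator $A=P_p\,\EE\pi(g)$ on $H^p$ satisfies $0\leqslant A\leqslant1$ and
\begin{equation}\label{EqDir}((1-A)\eta,\eta)=\tfrac1{4(n-1)}\sum_j\|\pi(e^{\ii sX_j})\eta-\eta\|^2,\quad\eta\in H^p.\end{equation}

Let $g_1,\ldots,g_m$ be independent copies of $g$, and fix $v_1,\ldots,v_m\in G_p$. Then $v_1g_1\cdots v_mg_m=wv_1\cdots v_m$, where $w$ is a product of $m$ independent conjugates of $g$. Hence $\|1-\EE w\|\leqslant ms^2$. Since $v_1\cdots v_m$ fixes $\xi$, from \eqref{EqCont} we get
$$\operatorname{Re}\big(\pi(v_1)\,\EE\pi(g)\cdots\pi(v_m)\,\EE\pi(g)\,\xi,\xi\big)\geqslant1-2\epsilon.$$
By Lemma \ref{LmP} we may replace the operators $\pi(v_i)$ by $P_p$ one after another. Thus $\eta_m=A^m\xi$ satisfies $(\eta_m,\xi)\geqslant1-2\epsilon$ and $\|\eta_m\|\leqslant1$. Moreover,
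$$((1-A)\eta_m,\eta_m)\leqslant\max_{0\leqslant y\leqslant1}(1-y)y^{2m}\leqslant\frac1{2m}=\frac{s_m^2}{\epsilon\delta}.$$
By \eqref{EqDir}, $\|\pi(e^{\ii s_mX_j})\eta_m-\eta_m\|\leqslant Cs_m$ with $C$ independent of $m$.

Pass to a subsequence along which $\eta_m$ converges weakly to some $\eta\in H^p$. For $\zeta\in\dom L(X_j)$ we have
$$|(\eta,L(X_j)\zeta)|=\lim s_m^{-1}\big|(\eta_m,\pi(e^{-\ii s_mX_j})\zeta-\zeta)\big|\leqslant C\|\zeta\|.$$
Since $L(X_j)$ is self-adjoint, $\eta\in D_p$. Finally, $\|\eta-\xi\|^2\leqslant4\epsilon$.
\end{proof}

\begin{Lm}\label{LmForm} Let $\eta\in D_p$. Then $L(x)\eta$ and $L(x^*)\eta$ are defined for all $x\in pM(1-p)$, and there are positive functionals $\omega^\pm$ on $(1-p)M(1-p)$ such that
$$\|L(x)\eta\|^2=\omega^+(x^*x),\quad\|L(x^*)\eta\|^2=\omega^-(x^*x),\quad q_p(\eta)=(\omega^++\omega^-)(1-p).$$
The form $q_p$ is $G_{1-p}$-invariant. If $p'\leqslant p$ is another basic projection, then $q_{p'}$ extends $q_p$.
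\end{Lm}
\begin{proof} For $v\in U(pMp)$ put $\tilde v=v+1-p$. Then $\tilde vx\tilde v^*=vx$ for $x\in pM(1-p)$. By \eqref{EqCov}, $\eta\in\dom L(x+x^*)$ for $x=ve_{1j}$, $j\geqslant2$. Such elements span $pM(1-p)$ over $\mathbb R$, so the first claim follows from Lemma \ref{LmAdd}.

Consider the sesquilinear forms
$$\beta^+(x,y)=(L(x)\eta,L(y)\eta),\qquad\beta^-(x,y)=(L(y^*)\eta,L(x^*)\eta)$$
on $pM(1-p)$. Since $\tilde v$ fixes $\eta$, \eqref{EqCov} gives $\beta^\pm(x,vy)=\beta^\pm(v^*x,y)$ for unitary $v$, and hence for all $v\in pMp$. Writing $y=\sum_{j\geqslant2}(ye_{j1})e_{1j}$ we obtain
$$\beta^\pm(x,y)=\omega^\pm(y^*x),\quad\text{where}\quad\omega^\pm(a)=\sum_{j\geqslant2}\beta^\pm(e_{1j}a,e_{1j}).$$
These functionals are positive because $a^*a=\sum_{j\geqslant2}(e_{1j}a)^*(e_{1j}a)$. The element $\ii e_{1j}-\ii e_{j1}$ is $G_p$-conjugate to $X_j$, so the parallelogram identity gives $\|L(X_j)\eta\|^2=\|L(e_{1j})\eta\|^2+\|L(e_{j1})\eta\|^2$. This proves the formula for $q_p(\eta)$. Consequently,
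\begin{equation}\label{EqFrame}q_p(\eta)=\sum_j\big(\|L(y_j)\eta\|^2+\|L(y_j^*)\eta\|^2\big)\end{equation}
for every finite family $y_j\in pM(1-p)$ with $\sum y_j^*y_j=1-p$.

For $u\in G_{1-p}$ take $y_j=u^*e_{1j}u$. Together with \eqref{EqCov} this shows that $\pi(u)\eta\in D_p$ and $q_p(\pi(u)\eta)=q_p(\eta)$.

Let $p'=e'_{11}\leqslant p$ be basic. We have $p'M(1-p')\subset pMp+pM(1-p)$ and $L(pMp)\eta=0$, so $\eta\in D_{p'}$. Compute $q_{p'}(\eta)$ by \eqref{EqFrame}, using the family of all elements $e'_{1j}(p-p')$ and $e'_{1j}(1-p)$. The former contribute $0$, and the latter contribute $q_p(\eta)$.
\end{proof}

By Lemma \ref{LmDense} the form $q_p$ corresponds to a positive self-adjoint operator $N_p$ in $H^p$. Set $R_p=(1+N_p)^{-1}P_p$. By Lemma \ref{LmForm} this operator commutes with $\pi(G_{1-p})$.

\begin{Lm}\label{LmNumber} For self-adjoint $a\in(1-p)M(1-p)$ one has $\|(\pi(e^{\ii a})-1)R_p\|\leqslant\|a\|$.
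\end{Lm}
\begin{proof} Every projection $f\leqslant1-p$ is a finite sum of orthogonal projections subequivalent to $p$. Indeed, put $z_j=e_{22}+\cdots+e_{jj}$ and $z_1=0$. The projection $f\wedge z_j-f\wedge z_{j-1}$ lies under $z_j$ and meets $z_{j-1}$ trivially, so by Kaplansky's formula it is subequivalent to $e_{jj}$. By norm approximation we may therefore assume that $a$ is a finite sum $\sum t_\alpha f_\alpha$, where $|t_\alpha|\leqslant\|a\|$, the $f_\alpha$ are orthogonal projections, and $f_\alpha=v_\alpha^*v_\alpha$ with $v_\alpha\in pM(1-p)$.

Let $W\subset D_p$ be the spectral subspace of $N_p$ for an interval $[j-1,j)$, $j\in\mathbb N$. It is $G_{1-p}$-invariant, so it splits into joint eigenspaces of the operators $L(f_\alpha)$. Let $\eta\in W$ be a unit joint eigenvector with eigenvalues $m_\alpha$.

The element $v_\alpha$ generates a copy of $M_2$, and $\eta$ is in the domain of all generators of the corresponding subgroup $U(2)\subset G$. On each isotypic component of this compact group the generators are bounded and satisfy the commutation relations. Summing over the components we get
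$$\|L(v_\alpha)\eta\|^2-\|L(v_\alpha^*)\eta\|^2=(L(f_\alpha-v_\alpha v_\alpha^*)\eta,\eta)=m_\alpha,$$
since $v_\alpha v_\alpha^*\in pMp$. Thus $m_\alpha=\omega^+(f_\alpha)-\omega^-(f_\alpha)$ and $\sum|m_\alpha|\leqslant q_p(\eta)\leqslant j$. It follows that on $W$ we have $\|\pi(e^{\ii a})-1\|\leqslant j\|a\|$, while $\|R_p\|\leqslant1/j$ there. The spaces $W$ reduce both operators and add up to $H^p$, which proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{PropBound}}] One has
$$(R_p\xi,\xi)=\sup_{\eta\in D_p}\big(2\operatorname{Re}(\xi,\eta)-\|\eta\|^2-q_p(\eta)\big).$$
So by Lemma \ref{LmForm} the operators $R_{p_r}$ increase. Let $R\leqslant1$ be their strong limit. If $R\xi=0$, then $P_{p_r}\xi=0$ for all $r$, and $\xi=0$ by Lemma \ref{LmP}.

Let $a\in M$ be self-adjoint and $a_r=(1-p_r)a(1-p_r)$. For $s\geqslant r$ the operator $\pi(e^{\ii a_r})$ commutes with $R_{p_s}$, and $\|(\pi(e^{\ii a_r})-1)R_{p_s}\|\leqslant\|a\|$. Let first $s\to\infty$ and then $r\to\infty$. Since $e^{\ii a_r}\to e^{\ii a}$ in $G$, we find that $R$ commutes with $\pi(G)$ and
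$$\|(\pi(e^{\ii a})-1)R\|\leqslant\|a\|.$$
Hence for $c=2,3,\ldots$ the spectral subspace of $R$ for $(\frac1c,\frac1{c-1}]$ is a subrepresentation bounded by $c$. As $R$ is injective, these subspaces add up to $H$.
\end{proof}

\section{Classification of representations.}\label{SecClass}
Here we prove Theorem \ref{ThClass}. Let $\pi$ be bounded by $c$. Fix a decomposition $M=M_n\otimes B$ with $n>2c$, and write $L_{ij}(b)=L(e_{ij}\otimes b)$ and $L_{ij}=L_{ij}(1)$. Then
\begin{equation}\label{EqComm}[L_{ij}(a),L_{rs}(b)]=\delta_{jr}L_{is}(ab)-\delta_{si}L_{rj}(ba).\end{equation}
The space $H$ is the sum of the joint eigenspaces $H_\mu$, $\mu\in\mathbb Z^n$, of $L_{11},\ldots,L_{nn}$. We call $\mu$ a \emph{weight} if $H_\mu\neq0$. Evaluating $L$ at $\sum\operatorname{sign}(\mu_i)e_{ii}$ we see that every weight satisfies $|\mu|:=\sum|\mu_i|\leqslant c$. The operator $L_{ij}(b)$ maps $H_\mu$ to $H_{\mu+\varepsilon_i-\varepsilon_j}$, where $\varepsilon_i$ are the standard basis vectors.

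Let $k,l\geqslant0$ be such that $k+l\leqslant c$ and
\begin{equation}\label{EqMax}|\mu|\leqslant k+l\quad\text{for all weights }\mu\text{ of }\pi.\end{equation}
Set
$$\nu=\nu(k,l)=(\underbrace{1,\ldots,1}_k,\underbrace{-1,\ldots,-1}_l,0,\ldots,0),\qquad E=H_\nu.$$
For $i\leqslant k$ and $j\leqslant l$ define operators on $E$ by $\lambda_i(b)=L_{ii}(b)$ and $\rho_j(b)=-L_{k+j,k+j}(b)$. The group $S$ acts on $E$ through permutation matrices in $U(n)$.

\begin{Prop}\label{PropE} Under assumption \eqref{EqMax} the following holds:
\begin{itemize}
\item[$1)$] $E$ is a symmetric multimodule of type $(k,l)$ over $B$;
\item[$2)$] if $\pi'$ is also bounded by $c$ and satisfies \eqref{EqMax}, and $\pi,\pi'$ are generated by their $\nu$-weight spaces $E,E'$, then restriction is a bijection $\Hom(\pi,\pi')\to\Hom(E,E')$ under which unitaries correspond to unitaries.
\end{itemize}
\end{Prop}
We first prove an auxiliary statement.

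\begin{Lm}\label{LmExt} Assume \eqref{EqMax} and let $\mu$ be a weight with $|\mu|=k+l$.
\begin{itemize}
\item[$1)$] If $\mu_i\geqslant0\geqslant\mu_j$, where $i=j$ is allowed, then $L_{ij}(B)H_\mu=0$.
\item[$2)$] If $\sum\mu_i=k-l$, then $E\neq0$.
\end{itemize}
\end{Lm}
\begin{proof} $1)$ For $i\neq j$ we have $|\mu+\varepsilon_i-\varepsilon_j|=k+l+2$, so the claim follows from \eqref{EqMax}. Let $I=\{i:\mu_i=0\}$. Then $|I|\geqslant n-c>c$. For distinct $i,j\in I$ the operator $L_{ii}(b)-L_{jj}(b)=[L_{ij}(b),L_{ji}]$ vanishes on $H_\mu$. So if $b$ is a projection and $i\in I$, then on $H_\mu$ we have $|I|L_{ii}(b)=L(\sum_{j\in I}e_{jj}\otimes b)$, and this operator has norm at most $c$. Since $L_{ii}(b)$ has integer spectrum, it vanishes on $H_\mu$. It remains to recall that projections span a norm dense subspace of $B$.

$2)$ For $\eta\in H_\mu$ one has $\|L_{ji}\eta\|^2-\|L_{ij}\eta\|^2=(\mu_i-\mu_j)\|\eta\|^2$. Hence $\mu-\varepsilon_i+\varepsilon_j$ is a weight whenever $\mu_i>\mu_j$. Using the zero coordinates we can thus split all coordinates of $\mu$ into $\pm1$'s without changing $|\mu|$ or $\sum\mu_i$. A permutation matrix carries the resulting weight to $\nu$.
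\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{PropE}}] The operators $-L_{ji}(b)$ satisfy \eqref{EqComm} for the opposite algebra of $B$, with all weights negated. So any computation made for the indices with $\nu_j=1$ has a counterpart for the indices with $\nu_j=-1$.

$1)$ Let $\nu_j=1$, $\nu_i\geqslant0$ and $i\neq j$. By Lemma \ref{LmExt} applied to $\nu+\varepsilon_i-\varepsilon_j$, the operator $L_{jj}(b)$ vanishes on $L_{ij}E$. Since $L_{ij}(b)=[L_{ij},L_{jj}(b)]$, we get
\begin{equation}\label{EqStrip}L_{ij}(b)=L_{ij}\lambda_j(b)\quad\text{on }E.\end{equation}
Now take $i$ with $\nu_i=0$. The operators $L_{ji}(a)$ and $L_{ii}(ba)$ vanish on $E$, so \eqref{EqComm} gives $L_{ji}(a)L_{ij}(b)=\lambda_j(ab)$ on $E$. Therefore
$$\lambda_j(ab)=L_{ji}(a)L_{ij}\lambda_j(b)=\lambda_j(a)\lambda_j(b).$$
Thus $\lambda_j$ is a unital $*$-homomorphism. For a projection $b$ the operator $\pi(\exp(\ii e_{jj}\otimes b))$ acts on $E$ as $1+(e^{\ii}-1)\lambda_j(b)$. By continuity of $\pi$, the map $\lambda_j$ preserves suprema of increasing nets of projections, so it is normal. Likewise the $\rho_j$ are unital normal $*$-antihomomorphisms. The ranges commute by \eqref{EqComm}, and $S$ permutes these maps by \eqref{EqCov}.

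$2)$ Let $\mathcal A$ be the algebra of operators on $E$ generated by all $\lambda_i(B)$, all $\rho_j(B)$ and $S$. Call a product $Z=L_{i_1j_1}(b_1)\cdots L_{i_mj_m}(b_m)$ \emph{balanced} if $\sum_s(\varepsilon_{i_s}-\varepsilon_{j_s})=0$. We show by induction on $m$ that $Z|_E\in\mathcal A$ for balanced $Z$. For $m=1$ this follows from the definitions and Lemma \ref{LmExt}.

Let $m\geqslant2$. By \eqref{EqComm}, reordering the factors changes $Z$ by shorter balanced products, so we may reorder them freely. The directed multigraph with edges $j_s\to i_s$ is an edge-disjoint union of simple cycles. If there are several cycles, the induction hypothesis applies to each of them. So assume that there is one cycle. If some factor has $\nu_{i_s}\geqslant0\geqslant\nu_{j_s}$, we move it to the right and obtain zero on $E$. Otherwise every factor has $\nu_{i_s}=-1$ or $\nu_{j_s}=1$. Then $\nu_{i_s}\leqslant\nu_{j_s}$ for all $s$, so $\nu$ is constant and nonzero on the cycle. By symmetry assume that its value is $1$. Moving the factors to the right in turn and using \eqref{EqStrip}, we reduce to the case when all $b_s=1$. Then $Z$ comes from the enveloping algebra of the subgroup $U(k)\subset U(n)$ acting on the first $k$ coordinates.

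Every weight $\mu$ occurring in the $U(k)$-span of $E$ has $\mu_i=\nu_i$ for $i>k$ and $\mu_1+\cdots+\mu_k=k$. By \eqref{EqMax}, $\mu_1,\ldots,\mu_k\geqslant0$. So this span is a direct sum of irreducible representations of $U(k)$ occurring in $(\mathbb C^k)^{\otimes k}$. On the $(1,\ldots,1)$-weight space of $(\mathbb C^k)^{\otimes k}$, permutations of the factors and permutation matrices act as the two regular representations of $S_k$. Since $Z$ commutes with the former, it acts there as a linear combination of the latter. The same linear combination gives $Z|_E$. This completes the induction.

Let $\mathcal M=\pi(G)''$ and let $P\in\mathcal M$ be the projection onto $E$. For products $Z$ which are not balanced, $PZP=0$. Hence $P\mathcal MP=\mathcal A''$ on $E$. If $E$ generates $\pi$, then $P$ has central support $1$, and restriction is a $*$-isomorphism of $\mathcal M'$ onto $(P\mathcal MP)'=\mathcal A'$. Applying this to $\pi\oplus\pi'$ we obtain the statement.
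\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThClass}}] Keep $c$ and $n>2c$ as above. Let $\K=V\otimes E$ be a symmetric multimodule of type $(k,l)$ with $k+l\leqslant c$ (see Subsection \ref{SubsecMod}). The representation $T$ in $\K^S$ is bounded by $c$ and satisfies \eqref{EqMax}. Put $v_0=\varepsilon_1\otimes\cdots\otimes\varepsilon_{k+l}$. The vectors $sv_0$, $s\in S$, form an orthonormal basis of the $\nu$-weight space of $V$. So
$$\eta\mapsto|S|^{-1/2}\sum_{s\in S}sv_0\otimes s\eta$$
is a unitary map of $E$ onto the $\nu$-weight space of $\K^S$. It intertwines the maps $\lambda_i$ and $\rho_j$. It also intertwines the actions of $S$, because the permutation matrix of $s$ sends $v_0\otimes\eta$ to $s^{-1}v_0\otimes\eta$. Thus Proposition \ref{PropE} recovers the multimodule $E$ from $\K^S$. Denote by $\K^1\subset\K^S$ the subrepresentation generated by the $\nu$-weight space.

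$1)$ Let $\pi\neq0$ be bounded by $c$, and let $\mu$ be a weight for which $d=|\mu|$ is maximal. Define $k,l$ by $k+l=d$ and $k-l=\sum\mu_i$. By Lemma \ref{LmExt}, $E=H_{\nu(k,l)}\neq0$. By Proposition \ref{PropE}, the subrepresentation generated by $E$ is equivalent to $\K^1$ for $\K=V\otimes E$. Its orthogonal complement has fewer weights than $\pi$. By induction we obtain:
\begin{itemize}
\item[$(*)$] $\pi$ is a finite direct sum of nonzero representations of the form $\K^1$, whose types $(k',l')$ satisfy $k'+l'\leqslant d$.
\end{itemize}

Let us show that $\K^1=\K^\circ$ for every $\K$ of type $(k,l)$ with $k+l\leqslant c$. The $\nu$-weight space lies in the subspace \eqref{EqTop} with $e=e_{11}+\cdots+e_{kk}$, so $\K^1\subset\K^\circ$. Let $W=\K^S\ominus\K^1$ and assume $W\neq0$. On $W$ we have $L(1)=k-l$, and $\nu$ is not a weight. By Lemma \ref{LmExt} all weights of $W$ satisfy $|\mu|<k+l$. By $(*)$, $W$ is a sum of subrepresentations of tensor representations of types $(k',l')$ with $k'+l'<k+l$ and $k'-l'=k-l$. Hence $k'<k$, and $L(e)\leqslant k-1$ on $W$ for every projection $e$. Therefore $W$ is orthogonal to all subspaces \eqref{EqTop}, and $\K^1=\K^\circ$.

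Now $1)$ follows from $(*)$ and Proposition \ref{PropBound} by collecting the summands of equal type.

$2)$ Let the types be $(k,l)\neq(k',l')$. If $k-l\neq k'-l'$, the scalar unitaries act by different characters. Otherwise, passing to adjoints if necessary, assume $k'<k$. Then $k$ is not an eigenvalue of any $L(e)$ in $\K'$. So an intertwiner from $\pi_\K$ to $\pi_{\K'}$ vanishes on all subspaces \eqref{EqTop}.

$3)$ Choose $c\geqslant k+l$ and write $\K=V\otimes E$, $\K'=V\otimes E'$. Consider the restriction maps
$$\Hom(\K,\K')\to\Hom(\pi_\K,\pi_{\K'})\to\Hom(E,E').$$
The second one is bijective by Proposition \ref{PropE}, and the composition is bijective by Subsection \ref{SubsecMod}. Hence the first one is bijective.
\end{proof}

\section{Property (T) of unitary groups.}\label{SecT}
In this section we prove Theorem \ref{ThT}. Until Corollary \ref{CoInf}, $M$ is a II$_1$ factor. For a probability measure $m$ on $G$ we write $\pi(m)=\int\pi(u)\,dm(u)$. In a multimodule $\K$ each pair $(\lambda_i,\rho_j)$ defines a bimodule structure. Let $C_{ij}$ be the projection onto its central vectors. By Lemma \ref{LmP} it belongs to the von Neumann algebra generated by $\lambda_i(M)$ and $\rho_j(M)$.

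We need two lemmas. The first gives a spectral gap when $k+l$ is bounded.

\begin{Lm}\label{LmGap} Let $\K$ be a multimodule of type $(k,l)$, not necessarily symmetric, and let $P$ be the projection onto the vectors fixed by $T(G)$.
\begin{itemize}
\item[$1)$] If $k+l>0$, then $P\leqslant\sum_{i,j}C_{ij}$.
\item[$2)$] Let $M$ have property (T). For all $K\in\mathbb N$ and $\epsilon>0$ there is a compactly supported probability measure $m$ on $G$ such that $\|T(m)-P\|\leqslant\epsilon$ for all multimodules with $k+l\leqslant K$.
\end{itemize}
\end{Lm}
\begin{proof} Write $M=M_n\otimes B$ with $n\geqslant k+l$, and $\K=V\otimes E$. If $k\neq l$, there are no nonzero $U(n)$-fixed vectors. Let $k=l>0$. For $s\in S_k$ and $a\in\{1,\ldots,n\}^k$ let $v_{s,a}\in V$ be the basis tensor having $\varepsilon_{a_i}$ in the positions $i$ and $k+s(i)$ for each $i$. Put $w_s=\sum_av_{s,a}$. By the first fundamental theorem of invariant theory, every $U(n)$-fixed vector has the form
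$$\xi=\sum_{s\in S_k}w_s\otimes\eta_s,\quad\eta_s\in E.$$
Here $\eta_s$ is the coordinate of $\xi$ at $v_{s,(1,\ldots,k)}$. For $u\in U(B)$ let $u^{[i]}=1+e_{ii}\otimes(u-1)$. The operator $T(u^{[i]})$ preserves $v\otimes E$ for every basis tensor $v$. For $i\leqslant k$ and $v=v_{s,(1,\ldots,k)}$ it acts there as $\lambda_i(u)\rho_{s(i)}(u^*)$. Hence
\begin{equation}\label{EqPair}\|\lambda_i(u)\eta_s-\rho_{s(i)}(u)\eta_s\|\leqslant\|T(u^{[i]})\xi-\xi\|.\end{equation}

$1)$ If $\xi$ is $G$-fixed, then by \eqref{EqPair} the vector $w_s\otimes\eta_s$ lies in the range of $C_{1,s(1)}$. So it suffices to check that $C_{1j}C_{1j'}=0$ for $j\neq j'$. The projection $C_{1j}$ is dominated by the projection onto $\sum_a\varepsilon_a\otimes\varepsilon_a$ in the positions $1$ and $k+j$. The product of two such projections has norm $1/n$, and $n$ can be taken arbitrarily large.

$2)$ Take $n=K$. Choose $F\subset U(B)$ satisfying \eqref{EqCJ} for $B$, and let $F'$ consist of the elements $u^{[i]}$, $u\in F$, $i\leqslant n$, and their inverses. Put $\Delta(\xi)=\max_{g\in F'}\|T(g)\xi-\xi\|$.

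Let $\xi$ be $U(n)$-fixed as above. For given $s$ the projections of $E$ onto the central vectors of the pairs $(\lambda_i,\rho_{s(i)})$ commute. By \eqref{EqPair} and \eqref{EqCJ}, $\eta_s$ is within $kC\Delta(\xi)$ of a vector $\eta_s'$ central for all these pairs. The vector $\sum w_s\otimes\eta_s'$ is $G$-fixed. Thus $\|\xi-P\xi\|\leqslant C'\Delta(\xi)$, where $C'$ depends only on $M$ and $K$. This inequality is trivial when $k\neq l$ or $k=l=0$.

For arbitrary $\xi\in\K$, let $\xi_0$ be its average over $U(n)$. Then
$$\|\xi-P\xi\|\leqslant(1+2C')\|\xi-\xi_0\|+C'\Delta(\xi).$$
Let $\sigma$ be the convex combination of the point mass at $1$, the Haar measure of $U(n)$ and the uniform measure on $F'$, with weights $\frac12,\frac14,\frac14$. Then $T(\sigma)\geqslant0$ and
$$((1-T(\sigma))\xi,\xi)\geqslant\tfrac14\|\xi-\xi_0\|^2+\tfrac1{8|F'|}\Delta(\xi)^2\geqslant\gamma\|\xi-P\xi\|^2$$
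with $0<\gamma<1$ depending only on $M$ and $K$. So $\|T(\sigma)^r-P\|\leqslant(1-\gamma)^r$, and a convolution power of $\sigma$ has the required property.
\end{proof}

The second lemma shows that when $k+l$ is large, a vector of $\pi_\K$ is far from being fixed by $G_p$ for a random projection $p$, even one of small trace.

\begin{Lm}\label{LmRandom} Let $t=1/r$, where $r\geqslant2$ is an integer. For $n$ divisible by $r$ fix a unital copy of $M_n$ in $M$, and let $p\in M_n$ be a uniformly distributed projection with $\tau(p)=t$. Then in every representation $\pi_\K$ of type $(k,l)$
$$\|\EE P_p\|\leqslant(1-t)^{\max(k,l)}+\epsilon_n,$$
where $\epsilon_n$ depends only on $n,k,l,t$ and tends to $0$ as $n\to\infty$.
\end{Lm}
\begin{proof} We work with $T$ on the whole of $\K$. Decompose $\K$ into joint eigenspaces of the projections $\lambda_i(p)$ and $\rho_j(p)$. Each of them is a multimodule over $pMp$, formed by those maps which send $p$ to the identity, and $G_p$ acts on it by the tensor representation. The component of type $(0,0)$ is the range of
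$$J_p=\prod_i\lambda_i(1-p)\prod_j\rho_j(1-p).$$
Lemma \ref{LmGap} applied to $pMp$ gives
\begin{equation}\label{EqPp}P_p\leqslant J_p+\sum_{i,j}C_{ij}^p,\end{equation}
where $C_{ij}^p$ is the projection onto the $pMp$-central vectors in $\lambda_i(p)\rho_j(p)\K$.

Let us estimate $C_{ij}^p$. A central vector defines a tracial functional on $M$, so
\begin{equation}\label{EqTrace}C_{ij}\lambda_i(x)C_{ij}=\tau(x)C_{ij}.\end{equation}
Choose $r\times r$ matrix units $f_{ab}$ with $f_{11}=p$ and $\sum f_{aa}=1$. If $\zeta$ is in the range of $C^p_{ij}$, then $\zeta'=\sum_a\lambda_i(f_{a1})\rho_j(f_{1a})\zeta$ is in the range of $C_{ij}$, and $\lambda_i(p)\zeta'=\zeta$. By \eqref{EqTrace} the operator $t^{-1/2}\lambda_i(p)C_{ij}$ is a partial isometry. Hence
$$C_{ij}^p\leqslant t^{-1}\lambda_i(p)C_{ij}\lambda_i(p).$$

Let $\xi\in\K^\circ$ be a unit vector. Since $\lambda_i(e)\rho_j(1-e)C_{ij}=0$ for every projection $e$, we have $C_{ij}\xi=0$. Let $x_1,\ldots,x_{n^2-1}$ be a $\tau$-orthonormal basis of the traceless Hermitian matrices, and write $p-t=\sum c_ax_a$. Irreducibility of the adjoint representation gives $\EE c_ac_b=\delta_{ab}\,t(1-t)/(n^2-1)$. By \eqref{EqTrace} the operators $\lambda_i(x_a)C_{ij}\lambda_i(x_a)$ are mutually orthogonal projections. Therefore
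$$\EE\|C_{ij}^p\xi\|^2\leqslant\frac1t\,\EE\|C_{ij}\lambda_i(p-t)\xi\|^2=\frac{1-t}{n^2-1}\sum_a\|C_{ij}\lambda_i(x_a)\xi\|^2\leqslant\frac1{n^2-1}.$$

It remains to estimate $J_p$. By symmetry assume $k\geqslant l$. Then $\|\EE J_p\|$ is at most the norm of $\EE(1-p)^{\otimes k}$ in $(\mathbb C^n)^{\otimes k}$. The latter operator commutes with $U(n)$ and $S_k$. So it is scalar on the Schur--Weyl component of each Young diagram $\alpha$ with $k$ boxes. Taking traces and using the hook-content formula, we find that this scalar equals
$$\frac{\dim\mathbb S_\alpha(\mathbb C^{(1-t)n})}{\dim\mathbb S_\alpha(\mathbb C^n)}=\prod_{(a,b)\in\alpha}\frac{(1-t)n+b-a}{n+b-a},$$
where $\mathbb S_\alpha$ is the Schur functor. This tends to $(1-t)^k$. Now the lemma follows from \eqref{EqPp}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThT}}] Assume that $M$ has property (T). For $j\geqslant1$ set $t_j=4^{-j}$, and choose integers $1=K_0<K_1<K_2<\cdots$ with $(1-t_j)^{K_j/2}\leqslant\frac18$. We will construct probability measures $m_j$, $j\geqslant0$, supported on compact sets $Q_j\subset\{u:\|u-1\|_2\leqslant2^{1-j}\}$, such that
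\begin{equation}\label{EqRange}\|\pi_\K(m_j)\|\leqslant\tfrac12\quad\text{whenever}\quad K_j\leqslant k+l<K_{j+1}.\end{equation}

By Theorem \ref{ThClass}, $\pi_\K$ has no nonzero fixed vectors if $k+l>0$. So Lemma \ref{LmGap} provides $m_0$.

Let $j\geqslant1$. Only finitely many types occur in \eqref{EqRange}. By Lemma \ref{LmRandom} with $t=t_j$, there is $n$ such that $\|\EE P_p\|\leqslant\frac14$ for all of them. Fix a projection $f\in M_n$ with $\tau(f)=t_j$. The factor $fMf$ has property (T) by Subsection \ref{SubsecT}. As in the proof of Lemma \ref{LmRandom}, the restriction of $T$ to $G_f$ is a direct sum of tensor representations of types $(k',l')$ with $k'+l'\leqslant k+l$. So Lemma \ref{LmGap} gives a compactly supported probability measure $m'$ on $G_f$ with $\|\pi_\K(m')-P_f\|\leqslant\frac14$ whenever $k+l<K_{j+1}$.

Let $m_j$ be the distribution of $wgw^*$, where $g$ has distribution $m'$ and $w$ is an independent Haar distributed element of $U(n)$. Then $\|\pi_\K(m_j)-\EE P_p\|\leqslant\frac14$, which gives \eqref{EqRange}. Also $\|wgw^*-1\|_2\leqslant2\sqrt{t_j}=2^{1-j}$, as required.

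The products $u_0u_1\cdots u_j$, where $u_i\in Q_i$, converge uniformly on the compact space $\prod_iQ_i$. The limit is a continuous map to $G$. Let $Q$ be its image and $m$ the image of the measure $\prod_im_i$. Then $Q$ is compact, and in every representation $\pi(m)$ is the strong limit of $\pi(m_0)\cdots\pi(m_j)$. All these factors are contractions. So \eqref{EqRange} implies $\|\pi_\K(m)\|\leqslant\frac12$ for all types except $(0,0)$. By Theorem \ref{ThClass}, $\|\pi(m)\|\leqslant\frac12$ for every representation $\pi$ without nonzero fixed vectors. For a unit vector $\xi$ of such a representation we obtain
$$\sup_{u\in Q}\|\pi(u)\xi-\xi\|^2\geqslant2-2\operatorname{Re}(\pi(m)\xi,\xi)\geqslant1.$$
Thus $G$ has property (T).

The converse is a standard convexity argument. Assume that $M$ does not have property (T). Then there is a net of unit vectors $\xi_\alpha$, in bimodules without nonzero central vectors, such that $\|x\xi_\alpha-\xi_\alpha x\|\to0$ for all $x\in M$. Every weak$^*$ cluster point of the normal states $x\mapsto(x\xi_\alpha,\xi_\alpha)$ or $x\mapsto(\xi_\alpha x,\xi_\alpha)$ is tracial and so equals $\tau$. Hence these pairs of states converge weakly to $(\tau,\tau)$ in $M_*\oplus M_*$. By Mazur's theorem, convex combinations from any tail of the net approximate $(\tau,\tau)$ in norm. Convex combinations are realized by direct sums of bimodules.

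So for every finite $F\subset G$ and $\delta>0$ there are a bimodule without nonzero central vectors and a unit vector $\xi$ in it such that $\|u\xi-\xi u\|\leqslant\delta$ for $u\in F$, and
$$\max(\|x\xi\|^2,\|\xi x\|^2)\leqslant\|x\|_2^2+\delta^2\|x\|^2\quad\text{for all }x\in M.$$
Given a compact set $Q\subset G$, take for $F$ a $\delta$-net in $Q$. Then $\|u\xi u^*-\xi\|\leqslant(1+2\sqrt5)\delta$ for all $u\in Q$, while the tensor representation in this bimodule has no nonzero fixed vectors. Since $\delta$ is arbitrary, $Q$ is not a Kazhdan set.
\end{proof}

For finite-dimensional factors $U(M)$ is compact. For the remaining factors Theorem \ref{ThClass} lets us repeat Bekka's argument from \cite{Be}.

\begin{Co}\label{CoInf} If $M$ is a properly infinite von Neumann algebra, then $U(M)$ has a Kazhdan set consisting of two elements.
\end{Co}
\begin{proof} Embed $\mathcal B(\ell^2(F_2))$ in $M$ unitally and normally, where $F_2$ is the free group on two generators. The regular representation then embeds $F_2$ in $U(M)$. In a multimodule with $k+l>0$, one of the maps $\lambda_1,\rho_1$ splits off a tensor factor $\ell^2(F_2)$. By Fell's absorption principle, $T|_{F_2}$ is a multiple of the regular representation. By Theorem \ref{ThClass} the same is true for every representation of $U(M)$ without nonzero fixed vectors. Since $F_2$ is not amenable, its two generators form a Kazhdan set.
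\end{proof}

\end{document}
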